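\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\m{{\mathfrak m}} \def\p{{\mathfrak p}} \def\PP{{\mathbb P}}
\def\cP{{\mathcal P}} \def\sO{{\mathcal O}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{disc}[thm]{Discussion}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem*{cl}{Claim}

\begin{document}

\title[Reduction numbers of graded domains]{The Eisenbud--Goto bound for
reduction numbers in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

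\begin{abstract}
The reduction number $r(R)$ of a standard graded algebra is a lower bound for
its Castelnuovo--Mumford regularity. We prove that $r(R)\le e(R)-\codim R$ for
every standard graded domain over an algebraically closed field, although the
same inequality for the regularity is known to fail. There is no restriction on
the characteristic, the dimension, the codimension or the singularities. The
proof is carried out in characteristic $p$, for every $p$, and uses the
Cohen--Macaulay property of absolute integral closures.
\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a standard graded algebra of dimension $d$ over an algebraically
closed field $k$. If $J$ is generated by a linear system of parameters, let
$r_J(R)$ be the top degree of $R/J$. The least value of $r_J(R)$ is the
\emph{reduction number} $r(R)$. It is attained when $J$ is general \cite{Tr2},
and it is the largest degree needed to generate $R$ over a general Noether
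normalization. Write $e(R)$ for the multiplicity and put
$\codim R=\dim_kR_1-d$.

Eisenbud and Goto \cite{EG} conjectured that $\reg R\le e(R)-\codim R$ when $R$
is a domain. Since $r(R)\le\reg R$ by \cite{Tr1}, their conjecture predicts a
positive answer to the following question.

\begin{ques}\label{introques}
Is $r(R)\le e(R)-\codim R$ for every standard graded domain $R$ over $k$?
\end{ques}

The answer is yes whenever the regularity conjecture holds, for instance for
Cohen--Macaulay domains \cite{EG} and for curves \cite{GLP}. However,
McCullough and Peeva \cite{MP} showed that the regularity of a domain is not
bounded by any polynomial in its multiplicity. Working directly with reduction
numbers, Vasconcelos \cite{Va} proved in characteristic zero that $r(R)$ is less
than the arithmetic degree. For a domain this says $r(R)\le e(R)-1$. Hoa and
St\"uckrad \cite{HS} answered Question~\ref{introques} for simplicial toric
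rings. A bound in the opposite direction, for $e(R)$ in terms of $r(R)$, is
studied in \cite{CK}. We answer the question in general.

\begin{thm}[Theorems \ref{mainp} and \ref{main0}]
Let $R$ be a standard graded domain over an algebraically closed field of any
characteristic. Then
$$r(R)\le e(R)-\codim R.$$
\end{thm}

Equality holds for hypersurfaces and for varieties of minimal degree.

Put $c=\codim R$ and $N=e(R)-c+1$. Projecting $\Proj R$ from $c-1$ of its points
gives a hypersurface of degree at most $N$, a construction used systematically
by Noma \cite{No}. The resulting equations involve few variables. In small
characteristic this is a serious obstacle, because a monomial in many variables
need not be a linear combination of forms in few variables. We therefore
construct equations of degree $N$ with a prescribed monomial part. They come
from products over the sheets of a projection, with different variables on
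different sheets. The coefficients of these products have poles, which we remove
using the theorem of Hochster and Huneke \cite{HH} on absolute integral closures
together with the Frobenius map. This accounts for the monomials involving fewer
than $d$ variables. The others are excluded by an estimate of the Hilbert
function.

Section 1 collects facts on general linear sections. The equations are
constructed in \S2 under a condition on certain tangent hyperplanes, and this
condition is analyzed in \S3. We prove the theorem in positive characteristic
in \S4 and deduce the case of characteristic zero in \S5.

\section{Preliminaries on General Linear Sections}

Until \S5 the field $k$ is algebraically closed of characteristic $p>0$.

\begin{notation}
Write $R=S/I$, where $S=\operatorname{Sym}V$ and $I$ is a homogeneous prime
ideal containing no linear form. Put
$$d=\dim R,\quad c=\codim R\ge1,\quad e=e(R),\quad N=e-c+1,\quad
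P(n)=\binom{n+d-1}{d-1}.$$
Let $X=\Proj R$. We represent points by vectors of $V^*$, and angle brackets
denote linear spans. For a smooth point $q\in X$, let $T_q\subseteq V^*$ be the
$d$-dimensional tangent space to the affine cone. We call $X$ \emph{strange} if
some nonzero vector lies in $T_q$ for all general $q$. Cones are strange.
\end{notation}

We use the following results.

\begin{thm}\label{known}
\begin{enumerate}
\item[(1)] \textup{(\cite{GLP}, \cite{Tr1})} If $d=2$, then
$r(R)\le\reg R\le e-c$.
\item[(2)] \textup{(\cite{Ho})} Let $A$ be a regular local ring of
characteristic $p$ with regular parameters $x_1,\dots,x_n$. A map from $A$ to a
finitely generated module $M$, sending $1$ to $u$, splits if and only if
$(x_1\cdots x_n)^{t-1}u\notin(x_1^t,\dots,x_n^t)M$ for all $t\ge1$. This
condition holds for $u=1$ in every integral extension domain of $A$.
\item[(3)] \textup{(\cite{HH})} If $A$ is a complete local domain of
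characteristic $p$, then every system of parameters of $A$ is a regular sequence
on the absolute integral closure $A^+$.
\end{enumerate}
\end{thm}

The next estimate is also well known; compare \cite{KM}.

\begin{lem}\label{hilb}
We have $\dim_kR_n\le P(n)+(e-1)P(n-1)$ for all $n\ge1$.
\end{lem}

\begin{proof}
The same bound holds for $h^0(\sO_X(n))$. For a curve it reads
$h^0(\sO_X(n))\le en+1$. In higher dimension a general hyperplane section is
integral, and we use induction on $d$ and $n$.
\end{proof}

\begin{disc}\label{section}
Let $L\subseteq V^*$ be a general subspace of dimension $c+1$. Then
$\Gamma=X\cap\PP(L)$ consists of $e$ smooth points which span $L$, and
$T_q\cap L=\langle q\rangle$ for $q\in\Gamma$. The variety of pairs consisting
of a subspace $L$ and an ordered $i$-tuple of independent points of
$X\cap\PP(L)$ is irreducible. Hence \emph{every} independent $i$-tuple in
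$\Gamma$ is a general $i$-tuple of points of $X$.

Project $X$ from $i\le c-1$ independent points of $\Gamma$. The image of $L$ is
a general subspace, and it meets the image of $X$ exactly in the images of the
points of $\Gamma$ outside the center. So the image of $X$ has codimension
$c-i$, and its degree is the number of these image points. In particular, for
$i=c-1$ we get a hypersurface of degree at most $N$.

Consider the condition
\begin{equation}\tag{G}
\text{the span of $c-1$ general points of $X$ contains no other point of $X$.}
\end{equation}
If (G) holds and $i\le c-2$, then the projection from $i$ general points has
degree $e-i$. It therefore has the same $N$, and it again satisfies (G).
\end{disc}

Condition (G) can fail in positive characteristic, but then the theorem is easy.

\begin{lem}\label{notG}
If \textup{(G)} fails, then $r(R)\le e-c$.
\end{lem}

\begin{proof}
Let $i$ be least such that the span of $i+1$ independent points of $\Gamma$
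contains a further point of $\Gamma$. Then $1\le i\le c-2$, and the further
point has nonzero coefficients on all $i+1$ points. Let
$q_1,\dots,q_c\in\Gamma$ be independent. Combining $q_c$ with each $i$-subset of
the others, we find at least $1+\binom{c-1}{i}\ge c$ points of $\Gamma$ in
$\langle q_1,\dots,q_c\rangle\setminus\langle q_1,\dots,q_{c-1}\rangle$. Hence
the projection from $c-1$ general points is a hypersurface of degree
$e'\le e/c$.

Take $c+1$ independent points of $\Gamma$ as the coordinate points of $L$. For
each pair of coordinates, projection from the other $c-1$ points gives an
element of $I_{e'}$ whose restriction to $L$ is a nonzero binary form in that
pair. Thus $I_{e'}$ has finitely many zeros in $\PP(L)$, and none on a general
hyperplane $\Lambda\subset L$. Its restriction to $\Lambda$ then contains a
regular sequence of length $c$, so $r(R)\le c(e'-1)\le e-c$.
\end{proof}

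\section{Equations with a Prescribed Monomial}

In this section and the next we assume $c\ge2$ and put $m=c-1$, so that $N=e-m$.

A \emph{frame} for $X$ consists of smooth points $q_1,\dots,q_m\in X$ and a
vector $o$, spanning a $c$-dimensional space $\Lambda$, such that
$X\cap\PP(\Lambda)$ is the reduced scheme $\{q_1,\dots,q_m\}$. We choose a basis
$x_1,\dots,x_d,y_1,\dots,y_m,z$ of $V$ in which the $x_i$ vanish on $\Lambda$
and $y_1,\dots,y_m,z$ restrict to the basis dual to $q_1,\dots,q_m,o$. Put
$T_a=T_{q_a}$, and let $h_a$ be an equation of the hyperplane $T_a+\Lambda$.

Let $\widetilde X$ be the blowup of $X$ at the $q_a$, with exceptional divisors
$E_a$. The $x_i$ define a morphism $\pi:\widetilde X\to\PP^{d-1}$ of degree $N$,
which maps $E_a$ isomorphically onto the hyperplane $h_a=0$. Let
$\Pi\subseteq\PP^{d-1}$ be the intersection of these hyperplanes.

\begin{defn}
A frame is \emph{good} if $m<d$, the forms $h_1,\dots,h_m$ are independent,
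$\pi$ is separable, and for general $\xi\in\Pi$ no connected component of
$\pi^{-1}(\xi)$ meets two of the $E_a$.

A monomial $\mu=y_1^{\alpha_1}\cdots y_m^{\alpha_m}z^\beta$ of degree $N$ is
\emph{pure} if it is a power of a single $y_a$. It \emph{lifts} if there is
$f\in I_N$ with $f|_\Lambda=\mu$ and $\deg_{y_a}f\le\alpha_a$ for all $a$.
\end{defn}

Whether $\mu$ lifts does not depend on the choice of basis.

\begin{thm}\label{lift}
For a good frame, every monomial of degree $N$ in $y_1,\dots,y_m,z$ which is not
pure lifts.
\end{thm}

We first need a splitting which respects a given divisor.

\begin{lem}\label{local}
Let $D$ be a complete regular local ring of characteristic $p$ with regular
parameters $x_1,\dots,x_m$. Let $C$ be a module-finite extension domain, and let
$\p$ be a prime of $C$ lying over $x_1D$. Then there is a $D$-linear map
$\varphi:C\to D$ with $\varphi(1)=1$ and $\varphi(\p)\subseteq x_1D$.
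\end{lem}

\begin{proof}
Since $C\subseteq x_1^{-1}\p$, it is enough to split $D\to x_1^{-1}\p$. If this
map does not split, Theorem~\ref{known}(2) gives a relation
$$x_1^t(x_2\cdots x_m)^{t-1}=x_1^tr_1+\dots+x_m^tr_m,\qquad r_i\in\p.$$
By Theorem~\ref{known}(3), $(x_2\cdots x_m)^{t-1}-r_1\in(x_2^t,\dots,x_m^t)D^+$.
Reduce modulo a prime of $D^+$ lying over $\p$. The result contradicts
Theorem~\ref{known}(2) for $D/x_1D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
We may take $x_a=h_a$ for $a\le m$. Put $A=k[x_1,\dots,x_d]$ and
$h=x_1\cdots x_m$. The fraction field $F$ of $R$ is separable of degree $N$ over
the fraction field $K$ of $A$. Let $\widetilde F$ be its normal closure, and let
$\Sigma$ be the set of the $N$ embeddings of $F$ in $\widetilde F$ over $K$. Let
$B_0$ and $B$ be the integral closures of $A$ in $F$ and $\widetilde F$. Then
$\Proj B_0$ is the Stein factorization of $\pi$ on the normalization of
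$\widetilde X$, and $E_a$ defines a height one prime $\mathfrak e_a$ of $B_0$,
of residue degree one over $x_aA$.

The form $z$ vanishes at every $q_a$, so $z\in B_0$. The form $y_a$ vanishes at
$q_b$ for $b\ne a$, so its only pole on $B_0$ is a simple pole at
$\mathfrak e_a$. We have
\begin{equation}\label{poles}
x_a\prod_{\sigma\in\Sigma'}\sigma(y_a)\in B\qquad
\text{for every }\Sigma'\subseteq\Sigma .
\end{equation}
Indeed, fix an extension to $\widetilde F$ of the $x_a$-adic valuation, and let
$\epsilon$ be the ramification index of $\mathfrak e_a$. Exactly $\epsilon$ of
the $\sigma(y_a)$ have negative value, and each of these has value
$-1/\epsilon$. No other height one prime of $A$ gives a pole.

Let $D$ be the completion of $A_{(x_1,\dots,x_m)}$. Embed $\widetilde F$ in an
algebraic closure of the fraction field of $D$, and let $C$ be the integral
closure of $D$ in the compositum. This is a normal local domain, finite over
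$D$ and containing $B$. Put
$$O_a=\{\sigma\in\Sigma:\sigma(y_a)\notin C\}.$$
Each $O_a$ is nonempty, since $y_a$ is not integral over $A_{(x_1,\dots,x_m)}$.
The sets $O_a$ are pairwise disjoint. To see this, let $\mathfrak P$ be the
contraction to $B_0$, along $\sigma$, of the maximal ideal of $C$. If
$\sigma\in O_a\cap O_b$, then $\mathfrak P$ contains $\mathfrak e_a$ and
$\mathfrak e_b$ by normality. Since $\mathfrak P$ lies over $(x_1,\dots,x_m)$,
the general fiber over $\Pi$ has a connected component meeting $E_a$ and $E_b$.
Hence $a=b$.

Let $\mu=y^\alpha z^\beta$ be the given monomial. Renumber so that
$\alpha_a+|O_a|$ is largest for $a=1$. Then $\alpha_a+|O_a|\le N$ for $a>1$. Fix
$\sigma_0\in O_1$. We can write $\mu=\prod_{\sigma\in\Sigma}w_\sigma$, with each
$w_\sigma$ a variable, in such a way that
\begin{equation}\label{assign}
w_{\sigma_0}\ne y_1,\qquad\text{and}\qquad
w_\sigma\ne y_a\ \text{ if $a>1$ and $\sigma\in O_a$.}
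\end{equation}
This follows from Hall's marriage theorem: the sets of embeddings forbidden to
different variables are disjoint, and each variable alone has enough room
(for $y_1$, because $\alpha_1<N$).

Let $M\subseteq\widetilde F$ be the $A$-module generated by the products
$\prod_{\sigma\in\Sigma'}\sigma(w_\sigma)$ for $\Sigma'\subseteq\Sigma$,
including the empty product $1$.

\begin{cl}
There is an $A$-linear map $\psi:M\to A$ with $\psi(1)\notin(x_1,\dots,x_d)$.
\end{cl}

\begin{proof}[Proof of Claim]
Choose a height one prime $\p$ of $C$ at which $\sigma_0(y_1)$ has a pole. It
lies over $x_1D$. Let $b$ be one of the generators of $M$, and let $b_1$ be the
product of the conjugates of $y_1$ occurring in it. By \eqref{poles} and
\eqref{assign}, both $x_1b_1$ and $\sigma_0(y_1)x_1b_1$ lie in $C$, so
$x_1b_1\in\p$. The other factors of $b$ lie in $C$, again by \eqref{assign}.
Together with \eqref{poles} this shows that
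$$hM\subseteq\mathfrak r:=B\cap x_2\cdots x_m\p .$$
Lemma~\ref{local} gives an $A$-linear map $B\to D$ which sends $1$ to $1$ and
the ideal $\mathfrak r$ into $hD$. The formation of the kernel of
$\Hom_A(B,A)\to\Hom_A(\mathfrak r,A/hA)$ commutes with the flat base change to
$D$. So there is an $A$-linear map $\varphi:B\to A$ with
$\varphi(\mathfrak r)\subseteq hA$ and $\varphi(1)\notin(x_1,\dots,x_m)$.

Suppose that $(x_1\cdots x_d)^{t-1}\in(x_1^t,\dots,x_d^t)M$. Multiply by $h$,
raise to the power $Q=p^i$, apply $\varphi$, and cancel $h$. We get
$$\varphi(1)h^{Q-1}(x_1\cdots x_d)^{Q(t-1)}\in(x_1^{Qt},\dots,x_d^{Qt})A,$$
that is, $\varphi(1)\in(x_1,\dots,x_m,x_{m+1}^Q,\dots,x_d^Q)$. For large $Q$
this is false. By Theorem~\ref{known}(2), the map $A\to M$ splits after
localizing at $(x_1,\dots,x_d)$, which proves the claim.
\end{proof}

Consider
$$\Phi=\prod_{\sigma\in\Sigma}\bigl(w_\sigma\otimes1-1\otimes\sigma(w_\sigma)
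\bigr)\in F\otimes_K\widetilde F=\prod_{\sigma\in\Sigma}\widetilde F .$$
One factor vanishes in each component, so $\Phi=0$. Extend $\psi$ to a
$K$-linear map $\widetilde F\to K$ and apply $1\otimes\psi$. We obtain an
element $\psi(1)\mu+\sum_\nu a_\nu\nu$ of $I$, where $a_\nu\in A$ and $\nu$ runs
over the proper divisors of $\mu$. Its component of degree $N$ is, up to a
nonzero scalar, a lift of $\mu$.
\end{proof}

\section{Tangent Hyperplanes at General Points}

Throughout this section $X$ satisfies (G), the $q_a$ are general points of $X$,
and $o$ is a general vector. By Discussion~\ref{section} these data form a
frame, and $\pi$ is separable, since its fiber over $L/\Lambda$ consists of $N$
reduced points. The space of such frames is irreducible, so every generic
property is invariant under permutations of the $q_a$. We refer to this as
\emph{symmetry}.

We begin with strange varieties. They can be extended to varieties with a good
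frame.

\begin{prop}\label{strange}
If $X$ is strange but is not a cone, then every monomial of degree $N$ which is
not pure lifts.
\end{prop}

\begin{proof}
Let $v\ne0$ lie in all general tangent spaces. Then $v\notin\Lambda$, so we may
assume that $s=x_1$ is the only coordinate not vanishing on $v$. The ideal $I$
is stable under $\partial/\partial s$. It is therefore generated by polynomials
in $s^p$ and the other variables. As $X$ is not a cone, there is a largest
$Q=p^i\ge p$ such that $I$ is generated by polynomials in $u=s^Q$ and the other
variables. Let $R^\flat=k[u,x_2,\dots,x_d,y,z]/I^\flat$ be the corresponding
subring of $R$. By the maximality of $Q$, the ideal $I^\flat$ is not stable
under $\partial/\partial u$.

At a general point $q$, the Jacobian matrix of $I^\flat$ has rank $c$, and it
still has rank $c$ without the column of $u$. So there is a nonzero functional
$\kappa_q$ on $T_q^\perp$ with $\kappa_q(df(q))=(\partial f/\partial u)(q)$ for
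$f\in I^\flat$, where $df$ is computed in $S$. The form $h_a$ spans the subspace
of $T_a^\perp$ vanishing at $o$ and at the other $q_b$. These are general and
$X$ spans $V^*$, so $\kappa_a:=\kappa_{q_a}(h_a)\ne0$.

With new variables $t_1,\dots,t_m$ of degree one, put
$$R^\sharp=R^\flat[s,t_1,\dots,t_m]\Big/
\Bigl(s^Q+\sum_at_ay_a^{Q-1}-u\Bigr).$$
This standard graded ring is free over $R^\flat[t]$, and after inverting $y_1$
it is a polynomial ring over $R^\flat[y_1^{-1}]$. Hence it is a domain. The
$t_a$ form a regular sequence with $R^\sharp/(t)=R$. So $X^\sharp=\Proj R^\sharp$
has the same degree and codimension as $X$, our frame is a frame for $X^\sharp$,
and the projection is separable. The tangent hyperplanes are now
$h_a+\kappa_at_a$, and these are independent.

No $h_a$ involves $s$. On the locus $t_a=-h_a/\kappa_a$ ($1\le a\le m$), the
equation above therefore determines $s$ from a point of
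$\operatorname{Spec}R^\flat$. So this locus in $\operatorname{Spec}R^\sharp$ has
dimension $d$, which is also the dimension of the affine cone over the space
$\Pi$ attached to $X^\sharp$. Hence the general fiber over that space is finite,
and the frame is good for $X^\sharp$. Apply Theorem~\ref{lift} and set $t=0$.
\end{proof}

Let $\rho$ be the rank of $h_1,\dots,h_m$. Let $Y$ be the hypersurface obtained
by projecting $X$ from $G=\langle q_1,\dots,q_m\rangle$. Put
$$\cP_a=(T_a+G)^\perp .$$
This is a two-dimensional space of linear forms, $h_a$ is its member vanishing
at $o$, and its zero locus lies on $Y$.

\begin{prop}\label{rank}
If $X$ is not strange, then $\rho\ge\min\{m,d,N\}$.
\end{prop}

\begin{proof}
Assume that $\rho<m$ and $\rho<N$. We must show that $\rho\ge d$.

\emph{Step 1: $\dim\sum_a\cP_a=\rho+1$.} Let $H$ be the span of the $h_a$, and
choose $g_a\in\cP_a$ with $g_a(o)=1$. By symmetry, any $\rho+1$ of the $h_a$
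satisfy a relation $\sum\lambda_ah_a=0$, unique up to a scalar, with all
$\lambda_a\ne0$. When $o$ moves in a direction $\omega$, the form $h_a$ changes
to first order by $-h_a(\omega)g_a$. Differentiating the relation gives
$\sum\lambda_ah_a(\omega)g_a\in H$. The vectors $(\lambda_ah_a(\omega))_a$ fill
the hyperplane of vectors with sum zero. Hence $g_a-g_b\in H$ for all $a,b$, and
Step 1 follows.

Now let $q_c$ be a further general point of $X$. For $1\le a\le c$ let $h'_a$ be
an equation of the hyperplane $T_{q_a}+\langle q_1,\dots,q_c\rangle$, and let
$\rho'\le\rho$ be the rank of $h'_1,\dots,h'_m$.

\emph{Step 2: $\rho'=\rho$.} The member of $\cP_a$ vanishing at a vector depends
linearly on the class of that vector in $V^*/G$. If $\rho'<\rho$, some nonzero
minor of degree $\rho'+1$ therefore vanishes on $Y$, so
$\deg Y\le\rho'+1\le\rho<N$. By Discussion~\ref{section}, the space
$\langle q_1,\dots,q_c\rangle$ then contains a further point $q'$ of $\Gamma$.

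By (G), the projection from the $q_b$ with $b\ne a$ sends $q_a$ and $q'$ to the
same point. This is a general point of a hypersurface, hence a smooth point.
Thus $h'_a$ defines $T_{q'}+\langle q_1,\dots,q_c\rangle$ for every $a$. It
follows that $\rho'=1$ and $\deg Y\le2$. On the other hand, take $q_0\in\Gamma$
outside $\langle q_1,\dots,q_c\rangle$. The points $q_{c-1},q_c,q'$ have
distinct images under the projection from $q_0,q_1,\dots,q_{c-2}$, so
$\deg Y\ge3$. This is a contradiction.

\emph{Step 3.} By symmetry any $m$ of the $h'_a$ have rank $\rho<m$. So any $m$
of them span the same space $H'$, of dimension $\rho$. For $1\le b\le c$, let
$W_b$ be the space of Step 1 formed from the $m$ points other than $q_b$. It has
dimension $\rho+1$ and contains $H'$, so $W=\sum_bW_b$ has dimension at most
$\rho+c$. The space $W_b$ does not depend on $q_b$, and it contains $h'_b$.
Hence, for general $q\in X$, it contains the member of $T_q^\perp$ vanishing at
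all $q_a$ with $a\ne b$. As $b$ varies these $c$ forms span $T_q^\perp$. Thus
$T_q^\perp\subseteq W$ for general $q$. Since $X$ is not strange, $W=V$, and
$\rho\ge d$.
\end{proof}

\begin{prop}\label{good}
If $X$ is not strange, $d>m$ and $N>m$, then the frame is good.
\end{prop}

\begin{proof}
The $h_a$ are independent by Proposition~\ref{rank}. Suppose that the frame is
not good, so that $m\ge2$. For general $\xi\in\Pi$, consider the components of
positive dimension of $X\cap\PP\langle\Lambda,\xi\rangle$. Since
$X\cap\PP(\Lambda)$ is finite and reduced, they are curves, each $q_a$ lies on
at most one of them, and the degree of each is the number of $q_a$ on it. Some
connected union of these curves joins two of the $q_a$. By symmetry there are
only two possibilities.

\emph{Case 1: each $q_a$ lies on a line, and any two of these lines meet.} The
$q_a$ are independent, so the lines have a common point. It lies in
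$Z_m$, where $Z_i=T_1\cap\dots\cap T_i$, and it maps to $\xi$. Now $Z_m$ injects
into $V^*/\Lambda$, with image in the cone over $\Pi$. Hence $\dim Z_m=d-m>0$,
the common point is general in $Z_m$, and $\langle q_1,Z_m\rangle$ lies on $X$.

Extend the sequence by a further general point. The numbers
$\delta_i=\dim Z_{i-1}-\dim Z_i$ are nonincreasing. They are positive for
$i\le m+1$, because $X$ is not strange, and $\delta_2+\dots+\delta_m=m$. So
$\delta_2=2$ and $\delta_3=\dots=\delta_m=1$. For $3\le i\le m$, the hyperplane
$Z_i$ of $Z_{i-1}$ moves with $q_i$, again because $X$ is not strange. By
descending induction, $F_1=\langle q_1,Z_2\rangle$ lies on $X$. This is a
hyperplane in $T_1$, and $T_1$ does not lie on $X$, so $F_1$ depends only on
$q_1$. Define $F_2$ and $F_3$ in the same way from $q_2$ and a third general
point. As $\delta_3>0$, the spaces $T_1\cap T_3$ and $T_2\cap T_3$ are distinct
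hyperplanes of $F_3$. Hence $F_3\subseteq F_1+F_2$. So $X$ lies in the space
$F_1+F_2$, of dimension at most $d$, which is absurd.

\emph{Case 2: an irreducible curve $C_\xi$ of degree $m$ passes through all the
$q_a$.} We will contradict $e=N+m\ge2m+1$ by bounding $e$ in two ways.

The first bound is an argument going back to Fano; compare \cite{PR}. The curve
$C_\xi$ spans $G$ and one more vector, whose class modulo $G$ moves in a
projective variety of dimension $d-1-m$. So a general linear section $X_0$ of
$X$ of dimension $m$ through the $q_a$ contains one of these curves. Thus the
variety $X_0$, of degree $e$, has an irreducible curve of degree $m$ through $m$
general points. A form of degree $t$ vanishing on $X_0$ to order greater than
$tm/(m-1)$ at $m-1$ general points must then vanish on $X_0$. Counting
conditions as $t\to\infty$ gives
\begin{equation}\label{fano}
e\le m^m/(m-1)^{m-1}.
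\end{equation}
This excludes $m=2$. For $m\ge3$ the right side is less than $3m-2$, by
inspection for $m\le7$, and because it is less than $2.72\,m$ for $m\ge8$.

For the second bound, let $Z$ be the closure of the union of the $C_\xi$. It has
dimension $d-m$ and spans a vector space of dimension at least $d$, so
$\deg Z\ge m$. Project $X$ birationally from
$G'=\langle q_1,\dots,q_{m-1},o\rangle$ onto a hypersurface
$Y'\subset\PP^d$ of degree $N+1$. For $a<m$ the pencil $(T_a+G')^\perp$ has a
base locus $E'_a\subset Y'$, and $h_a$ is its member through $q_m$. These
pencils define a rational map $Y'\dashrightarrow(\PP^1)^{m-1}$. It is smooth at
$q_m$, since $h_1,\dots,h_m$ are independent. Let $\Omega\subset\PP^d$ be given
by $h_1=\dots=h_{m-1}=0$. The component of the fiber through $q_m$ is the image
of $Z$, which is the hyperplane $h_m=0$ of $\Omega$.

Every component of a general fiber contains a general point, which may serve as
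$q_m$. So the divisor $Y'\cap\Omega$ consists of some number $n\ge1$ of reduced
hyperplanes of this kind, together with the hyperplanes $E'_a\cap\Omega$. The
latter are distinct, because $C_\xi$ maps birationally onto a line, which meets
$E'_a$ only in the point corresponding to $q_a$. By symmetry they have a common
multiplicity $\delta\ge1$. Hence $N+1=n+(m-1)\delta$, that is,
$$e=n+(m-1)(\delta+1).$$
By \eqref{fano} we must have $\delta=1$. The $n$ varieties $Z$ are components of
$X\cap\{h_1=\dots=h_{m-1}=0\}$, so B\'ezout's theorem gives $nm\le e=n+2(m-1)$.
Thus $n\le2$ and $e\le2m$, a contradiction.
\end{proof}

We can now state what the proof of the main theorem needs.

\begin{cor}\label{equations}
Assume that $X$ is not a cone and that $N\ge3$.
\begin{enumerate}
\item[(1)] If a monomial $\mu$ of degree $N$ in $y_1,\dots,y_m,z$ is not pure
and involves at most $d-1$ of the $y_a$, then $\mu\in I|_\Lambda$.
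\item[(2)] For each $a$ there is $g_a\in I_N\cap k[x,y_a,z]$ which vanishes on
$\Lambda$ and has the form $y_a^{N-1}h_a+(\text{terms of lower degree in }y_a)$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Let $\mu$ involve $n$ of the $y_a$. We first show that $\mu$ lifts if $n<N$.
For $n=0$ use the equation of $Y$. If $X$ is strange, use
Proposition~\ref{strange}. So assume that $n\ge1$ and that $X$ is not strange.

Let $X'$ be the projection of $X$ from the points $q_a$ whose variables do not
occur in $\mu$. Write $X'$ as a cone, with a possibly zero vertex space $U$, over
a variety $X''$ which is not a cone. Then $X''$ has codimension $n+1$, satisfies
(G), has the same $N$, and inherits a general frame. We claim that its Krull
dimension $d''=d-\dim U$ exceeds $n$.

If $n=m$, then $X''=X$ and this is our hypothesis. Suppose $n<m$. The space $U$
injects into the vertex of $Y$. Since $Y$ contains no hyperplane, its vertex
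lies in the zero locus of every $\cP_a$. We have $\dim\sum\cP_a\ge\rho+1$, and
$Y\subset\PP^d$, so $\dim U\le d-\rho$. By Proposition~\ref{rank},
$d''\ge\rho\ge\min\{m,d,N\}>n$, as claimed.

Now $\mu$ lifts on $X''$, and hence on $X$. This follows from
Proposition~\ref{strange} if $X''$ is strange, and otherwise from
Proposition~\ref{good} and Theorem~\ref{lift}.

It remains to treat $n=N$, where $\mu$ is squarefree. Define $X'$ as above, and
replace one variable of $\mu$ by $z$. The new monomial lifts to a form vanishing
on $X'$. This form has a squarefree term, so its full polarization is a nonzero
multilinear form. Since $X'$ is nondegenerate, such a multilinear form is
nonzero at $N$ general points of $X'$. So, for a general frame, some form
vanishing on $X'$ has a restriction to $\Lambda$ in which $\mu$ occurs. The other
monomials of this restriction are not pure and involve fewer than $N$ of the
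$y_a$. Subtracting their lifts proves (1).

(2) Project $X$ from the $q_b$ with $b\ne a$ and from one more general point
$q'\in X$. The image is a hypersurface of degree at most $N$, smooth at the
image of $q_a$. The differential of its equation at $q_a$ is a nonzero member of
$\cP_a$ vanishing at $q'$. Two choices of $q'$ give a basis of $\cP_a$.
Multiplying the equations by powers of $y_a$ and combining them, we find
$g\in I_N\cap k[x,y_a,z]$ whose term of highest degree in $y_a$ is
$y_a^{N-1}h_a$. Then $g|_\Lambda$ is a combination of the monomials
$y_a^iz^{N-i}$ with $i\le N-2$. Subtract their lifts.
\end{proof}

\section{The Bound in Positive Characteristic}

\begin{thm}\label{mainp}
If $R$ is a standard graded domain over an algebraically closed field of
characteristic $p>0$, then $r(R)\le e(R)-\codim R$.
\end{thm}

Monomials in $d$ or more variables will be excluded by the following count. For
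a monomial $\mu$ and an integer $n$, call a divisor $\nu$ of $\mu$
\emph{$n$-admissible} if $2\le\deg\nu\le n$ and $\mu/\nu$ is divisible by the
$(n-\deg\nu)$th power of some variable.

\begin{lem}\label{count}
Let $\mu$ be a monomial of degree $N$ involving exactly $j$ variables, where
$j\ge d\ge3$. Then for some $n\le N$,
\begin{equation}\label{eqcount}
\sum_{\nu\ n\text{-admissible}}P(n-\deg\nu)>(N-2)P(n-1).
\end{equation}
\end{lem}

\begin{proof}
The ratios $P(n-i)/P(n-1)$ decrease as $d$ increases, so we may assume $d=j$.
Let $a$ be the largest exponent in $\mu$, and let $u$ be a variable with this
exponent. Let $n_i$ be the number of exponents which are at least $i$.

\emph{Case 1: $a=1$.} Take $n=3$. The quadratic divisors suffice, since
$j\binom j2>(j-2)\binom{j+1}2$.

\emph{Case 2: $a\ge4$, or $n_2=1$.} Take $n=a+1$, and put
$\bar P(i)=\binom{i+j}{j}$, so that $\bar P(a-1)=(a/j)P(a)$. Let $w\ne1$ divide
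$\mu/u^a$. All $u^iw$ of degree between $2$ and $n$ are admissible. Their total
contribution is $\bar P(a-1)$ if $\deg w=1$, and $\bar P(a+1-\deg w)$ otherwise.
The divisor $u^a$ is admissible too. So $u^a$ and the squarefree $w$ of degree
at most two contribute more than
$$\binom j2\frac aj\,P(a)\ge(a+j-3)P(a).$$
This proves \eqref{eqcount} when $n_2=1$, since then $N=a+j-1$.

For $a\ge4$ we also count the $w$ with exactly one exponent greater than one.
For $2\le i\le a$, let $G_i$ be the total contribution of the products of $y^i$
with the squarefree monomials in the $j-2$ variables other than $u$ and $y$.
The $G_i$ are nonincreasing. So a variable $y$ with exponent $\alpha$
contributes at least $\frac{\alpha-1}{a-1}(G_2+\dots+G_a)$. This gives a lower
bound which is an affine function of $N\in[a+j-1,aj]$. The left endpoint has
been treated.

At $N=aj$, the $w$ of degree at most four contribute $(a/j)P(a)E(a,j)$, where
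$$E(a,j)=\frac{(j-1)(j+2)}2+\binom{j+1}3\theta_1
+\left(\binom{j+2}4-\binom{j-1}2\right)\theta_1\theta_2$$
and $\theta_i=(a-i)/(a+j-i)$. We need $E(a,j)>j^2-2j/a$. The function $E$
increases with $a$. For $j\ge7$ we have $E(4,j)>(j-1)(5j-2)/4\ge j^2$. The
remaining values of $j$ are covered by
\begin{gather*}
E(4,6)>36,\qquad E(4,5)>24,\quad E(5,5)>25,\qquad E(4,4)=15,\quad E(5,4)>16,\\
E(4,3)=7.8,\quad E(5,3)>8,\quad E(7,3)>9 .
\end{gather*}

In the last two cases $a\le3$ and $N=j+n_2+n_3$. The numbers of quadratic and
cubic divisors of $\mu$ are
$$D_2=\binom j2+n_2,\qquad D_3=\binom j3+n_2(j-1)+n_3 .$$

\emph{Case 3: $a\le3$, $n_2\ge2$ and $n_3\le2$.} Take $n=4$. All quadratic and
cubic divisors are admissible, except for one quadratic divisor when
$(n_2,n_3)=(2,0)$. Ignoring this exception, it suffices to show that
$$\Delta=3(j+1)D_2+6D_3-(N-2)(j+1)(j+2)$$
is positive. It is affine in $n_2$. For $n_3=2$, its values at $n_2=2$ and
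$n_2=j$ are
$$\tfrac12\bigl(j(j-3)(3j-7)+4\bigr)>0\qquad\text{and}\qquad
\tfrac12(j^3-13j+24)>0 .$$
Lowering $n_3$ by one raises $\Delta$ by $(j+1)(j+2)-6$. Twice this amount
exceeds the loss $3(j+1)$ caused by the exception.

\emph{Case 4: $a=3$ and $n_3\ge3$.} Take $n=5$. All quadratic and cubic divisors
are admissible, and it suffices that $4(j+2)D_2+12D_3>(N-2)(j+2)(j+3)$. The
difference of the two sides is at least
$$4j^2(j-1)+n_2(16j-4)+36-(j+2n_2-2)(j+2)(j+3).$$
At $n_2=0$ and $n_2=j$ this equals $3j^3-7j^2+4j+48$ and $j^3-j^2-12j+48$. Both
are positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainp}]
The cases $c\le1$ are clear. Passing from a cone to its base changes neither $e$
nor $c$, and a reduction for the base gives one for the cone with the same
reduction number. So we may assume that $X$ is not a cone. By
Theorem~\ref{known}(1) and Lemma~\ref{notG}, we may also assume that $d\ge3$ and
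that (G) holds.

Choose a general frame, with coordinates $x,y,z$ as in \S2. Give the $x_i$
weight zero and the other variables weight one. Let $\theta$ be a general
$d$-tuple of linear forms in $y,z$, and let $I_t$ be obtained from $I$ by the
substitution $x\mapsto x+t\theta$. For general $t$, the forms $x$ are a general
linear system of parameters for $S/I_t\cong R$. Let $\operatorname{in}(I_t)$ be
the ideal of forms of highest weight. Let $I'$ be its limit as $t\to0$, taken in
a Grassmannian in each degree. Finally, let $I''$ be the initial ideal of $I'$
for any monomial order. Call a monomial \emph{standard} if it is not in $I''$.

Since $\Gamma$ spans $L$, the ideal $I_t$ contains no nonzero form of weight at
most one. Hence all $P(n)+cP(n-1)$ monomials of degree $n$ and weight at most
one are standard. By Lemma~\ref{hilb},
\begin{equation}\label{upper}
\#\{\text{standard monomials of degree $n$ and weight}\ge2\}\le(N-2)P(n-1).
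\end{equation}

Suppose that $r(R)\ge N$. Then $(S/(I_t,x))_N\ne0$, so there is a standard
monomial $\mu$ of degree $N$ in $y,z$. By \eqref{upper} we have $N\ge3$.

The ideal $I'$ contains $I|_\Lambda$, and hence all the monomials of
Corollary~\ref{equations}(1). It also contains
$$\lim_{t\to0}t^{-1}g_a(t\theta,y_a,z)
=y_a^{N-1}h_a(\theta)+(\text{terms divisible by }z).$$
Here $y_a^N$ has a nonzero coefficient. The other monomials are not pure and
involve at most $2\le d-1$ of the $y_b$. So $y_a^N\in I'$ as well. It follows
that $\mu$ involves at least $d$ variables.

\begin{cl}
For $n\le N$, the space $I''_n$ is stable under each substitution
$x_i\mapsto x_i+w$, where $w$ is one of $y_1,\dots,y_m,z$.
\end{cl}

\begin{proof}[Proof of Claim]
We adapt the usual proof that generic initial ideals are Borel-fixed
\cite[\S15.9]{Ei}. For a subspace $W\subseteq S_n$ of dimension $\dim I_n$, let
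$\omega(W)$ be the largest weight of a nonzero Pl\"ucker coordinate. An upper
bound on $\omega$ is a closed condition, and $\omega$ is unchanged by
substitutions preserving the span of the $x_i$. So the maximum of $\omega$ on
the closure of the $GL(V)$-orbit of $I_n$ is attained at $(I_t)_n$ for general
$t$. The space $I''_n$ lies in this closure, and its Pl\"ucker vector is
homogeneous of that maximal weight. The given substitution can only add terms of
greater weight to this vector, so it fixes $I''_n$.
\end{proof}

Suppose that $\nu w^l$ is standard, of degree at most $N$, and that $x_i$ does
not divide $\nu$. Then $\nu x_i^l$ is standard. Otherwise the claim would put
$\nu(x_i+w)^l$, and with it $\nu w^l$, in the monomial ideal $I''$. Divisors of
$\mu$ are standard, so we may apply this to $x_1,\dots,x_d$ in turn. We find
that if $\nu$ is an $n$-admissible divisor of $\mu$, then its product with any
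of the $P(n-\deg\nu)$ monomials of degree $n-\deg\nu$ in the $x_i$ is standard.
Now Lemma~\ref{count} contradicts \eqref{upper}. Therefore $r(R)\le N-1=e-c$.
\end{proof}

\begin{rem}
The proof uses that $J$ is general. It does not bound $r_J(R)$ for every linear
system of parameters $J$.
\end{rem}

\section{Passage to Characteristic Zero}

Theorem~\ref{mainp} asserts that a certain matrix has maximal rank, and this
property lifts from a special fiber.

\begin{thm}\label{main0}
If $R$ is a standard graded domain over an algebraically closed field $k$ of
characteristic zero, then $r(R)\le e(R)-\codim R$.
\end{thm}

\begin{proof}
Write $R=R_D\otimes_Dk$, where $D\subseteq k$ is a finitely generated
$\mathbb Z$-algebra and $R_D$ is a standard graded $D$-algebra. After inverting
an element of $D$, we may assume that all graded pieces of $R_D$ are free and
that all geometric fibers are domains \cite[9.7.7]{EGA}. The fibers then have
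the same $d$, $c$ and $e$ as $R$.

Consider the affine space over $D$ of $d$-tuples of linear forms. The condition
that a $d$-tuple generate the component of degree $N=e-c+1$ is open. By
Theorem~\ref{mainp} it holds at some point of positive characteristic. The
affine space is irreducible, so the condition holds at its generic point, and
hence at some $k$-point of the generic fiber. Thus $r(R)<N$.
\end{proof}

We finish with the corresponding statement for ideals. Let $\ell(\mathfrak a)$
denote the analytic spread of an ideal $\mathfrak a$, and $\mathcal F$ its
special fiber ring.

\begin{cor}
Let $\mathfrak a\ne0$ be an ideal minimally generated by $n$ forms of the same
positive degree in a standard graded domain over an algebraically closed field.
Then the reduction number of $\mathfrak a$ at the homogeneous maximal ideal is
at most $e(\mathcal F)-n+\ell(\mathfrak a)$.
\end{cor}

\begin{proof}
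The ring $\mathcal F$ is isomorphic to the subalgebra generated by the $n$
forms. It is therefore a domain of codimension $n-\ell(\mathfrak a)$, and its
reduction number is that of $\mathfrak a$.
\end{proof}

\begin{thebibliography}{EGA}

\bibitem[CK]{CK} D. T. Cuong and S. Kwak, \emph{The reduction number and degree
bound of projective subschemes}, Trans. Amer. Math. Soc. \textbf{373} (2020),
1153--1180.

\bibitem[Ei]{Ei} D. Eisenbud, \emph{Commutative algebra with a view toward
algebraic geometry}, Grad. Texts in Math. \textbf{150}, Springer, 1995.

\bibitem[EG]{EG} D. Eisenbud and S. Goto, \emph{Linear free resolutions and
minimal multiplicity}, J. Algebra \textbf{88} (1984), 89--133.

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie
alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem[GLP]{GLP} L. Gruson, R. Lazarsfeld and C. Peskine, \emph{On a theorem
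of Castelnuovo, and the equations defining space curves}, Invent. Math.
\textbf{72} (1983), 491--506.

\bibitem[HS]{HS} L. T. Hoa and J. St\"uckrad, \emph{Castelnuovo--Mumford
regularity of simplicial toric rings}, J. Algebra \textbf{259} (2003), 127--146.

\bibitem[Ho]{Ho} M. Hochster, \emph{Contracted ideals from integral extensions
of regular rings}, Nagoya Math. J. \textbf{51} (1973), 25--43.

\bibitem[HH]{HH} M. Hochster and C. Huneke, \emph{Infinite integral extensions
and big Cohen--Macaulay algebras}, Ann. of Math. \textbf{135} (1992), 53--89.

\bibitem[KM]{KM} J. Koll\'ar and T. Matsusaka, \emph{Riemann--Roch type
inequalities}, Amer. J. Math. \textbf{105} (1983), 229--252.

\bibitem[MP]{MP} J. McCullough and I. Peeva, \emph{Counterexamples to the
Eisenbud--Goto regularity conjecture}, J. Amer. Math. Soc. \textbf{31} (2018),
473--496.

\bibitem[No]{No} A. Noma, \emph{Generic inner projections of projective
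varieties and an application to the positivity of double point divisors}, Trans.
Amer. Math. Soc. \textbf{366} (2014), 4603--4623.

\bibitem[PR]{PR} L. Pirio and F. Russo, \emph{Varieties $n$-covered by curves of
degree $\delta$}, Comment. Math. Helv. \textbf{88} (2013), 715--757.

\bibitem[Tr1]{Tr1} N. V. Trung, \emph{Reduction exponent and degree bound for
the defining equations of graded rings}, Proc. Amer. Math. Soc. \textbf{101}
(1987), 229--236.

\bibitem[Tr2]{Tr2} N. V. Trung, \emph{Constructive characterization of the
reduction numbers}, Compositio Math. \textbf{137} (2003), 99--113.

\bibitem[Va]{Va} W. V. Vasconcelos, \emph{The reduction number of an algebra},
Compositio Math. \textbf{104} (1996), 189--197.

\end{thebibliography}

\end{document}
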